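\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title{\bf\Large Vorticity and second derivative estimates up to a no-slip wall
for weak solutions of the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract\quad{\small We study weak solutions of the three-dimensional
Navier-Stokes equations with the no-slip condition, in the half space or in a
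smooth bounded domain. If the initial vorticity is a finite measure, then every
weak solution has vorticity bounded in $L^1$ uniformly in time, and second
derivatives in the Lorentz space $L^{4/3,4}$ up to the boundary. This extends to
the no-slip problem the estimates found by Constantin and Lions in the absence
of boundaries, and improves the classical exponent $5/4$. The wall shear stress
belongs to $L^{3/2,3}$. The main step shows that the total vorticity created at
the wall is controlled by the initial vorticity and the energy dissipation. The
Helmholtz projection is unbounded in $L^1$, and we get around this by
decomposing the nonlinear term and weighting it with the inverse distance to the
wall.}

{\let\thefootnote\relax\footnotetext{Mathematics Subject Classification 35Q30, 76D05, 35B45}}

\section{Introduction and main results}

This paper is about the regularity which the energy alone imposes on a viscous
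incompressible flow near a solid wall. The flow solves the Dirichlet problem
\begin{equation}\label{NS}
\left\{
\begin{array}{lll}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=0&\mbox{in}&\Omega\times(0,T),\\
\nabla\cdot u=0&\mbox{in}&\Omega\times(0,T),\\
u=0&\mbox{on}&\Gamma\times(0,T),\\
u(x,0)=a&\mbox{in}&\Omega,
\end{array}
\right.
\end{equation}
where $0<T\le\infty$. Throughout, $\Omega$ is either the half space $\R^3_+$ or a
bounded domain of $\R^3$ with $C^\infty$ boundary, and $\Gamma=\partial\Omega$.
The unknowns are the velocity $u$ and the pressure $p$, and $\omega=\curl u$ is
the vorticity. We write $n$ for the outer normal and $d(x)$ for the distance from
$x$ to $\Gamma$. A change of the time unit reduces the problem to $\nu=1$.

Weak solutions of (\ref{NS}) exist for all time by the work of Leray and Hopf,
see \cite{So}. Their nonlinear term lies in $L^{5/4}$ of space-time. The linear
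theory of Solonnikov \cite{Sol} and of Giga and Sohr \cite{GS} then gives
$\nabla^2u\in L^{5/4}$ for positive times, locally up to the wall.

More is true when there is no boundary. The vorticity satisfies
\begin{equation}\label{vort}
\partial_t\omega+(u\cdot\nabla)\omega-\Delta\omega=(\omega\cdot\nabla)u,
\end{equation}
and the right-hand side is integrable in space-time. From this Constantin
\cite{Co} obtained periodic weak solutions with $\omega\in L^\infty(0,T;L^1)$ and
$\nabla^2u\in L^r$ for all $r<4/3$. Lions \cite{Li} reached the weak space
$L^{4/3,\infty}$ in $\R^3$. Local estimates for higher derivatives are due to
Vasseur \cite{Va} and to Choi and Vasseur \cite{CV}. Vasseur and Yang \cite{VY1}
proved that suitable weak solutions have $\nabla^2u\in L^{4/3,s}_{loc}$ for all
$s>4/3$. These are interior results, and the estimates of Yang \cite{Ya} in
bounded domains also degenerate at the boundary. On the wall itself, Vasseur and
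Yang \cite{VY2} proved a weak $L^{3/2}$ bound for certain local averages of the
vorticity.

To the best of our knowledge it has remained open whether the estimates of
Constantin and Lions hold up to a no-slip wall, even as a priori bounds for
smooth solutions. The obstacle is that the wall creates vorticity. The flux
$\partial_n\omega$ contains the tangential gradient of the wall pressure
\cite{Lig}, and the bound $\nabla p\in L^{5/4}$ does not give this quantity a
trace. Also, the Helmholtz projection $P$ and the Stokes semigroup are unbounded
in $L^1(\R^3_+)$, see \cite{DHP} and the recent study \cite{LWX}. In the half
plane, integrable or measure-valued vorticity has been treated through explicit
solution formulas \cite{Ma,Ab,DG}. Those works concern two-dimensional flows,
which are smooth for positive times.

Our purpose is to answer this question in the affirmative. Our approach resembles one
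used by Han and Schonbek \cite{HS} for the decay of
$\|\nabla^2u\|_{L^\infty}$ in the Boussinesq system. They do not try to bound $P$
in the endpoint space. They split off the gradient part of the nonlinear term,
which solves a Neumann problem, and they measure the nonlinear term with a weight
$x_n^{-\eta}$, $\eta<1$, which the no-slip condition can absorb. We work
at the other endpoint $L^1$, with $\eta=1$. Hardy's inequality then gives
\begin{equation}\label{hardy}
\int_\Omega\frac{|(u\cdot\nabla)u|}{d}\,dx\le C\int_\Omega|\nabla u|^2dx,
\end{equation}
and we prove that this weighted norm of the force controls the whole vorticity
flux through the wall. Inequality (\ref{hardy}) was used in convection by
Choffrut, Nobili and Otto \cite{CNO}, together with a maximal regularity estimate
for horizontally band-limited forces. Our estimate concerns only the wall, and it
needs no restriction on the frequencies.

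Let $\tilde a$ be the extension of $a$ by zero to $\R^3$, and let
$\|\cdot\|_\Mm$ be the total variation of a measure on $\R^3$. For smooth $a$ one
has $\|\curl\tilde a\|_\Mm=\|\curl a\|_{L^1(\Omega)}+\|n\times a\|_{L^1(\Gamma)}$.
Set
$$
D=\int_0^T\!\!\int_\Omega|\nabla u|^2dx\,dt,\qquad M=\|\curl\tilde a\|_\Mm+D.
$$

\begin{theorem}\label{th:1}
Let $a\in L^2_\sigma(\Omega)$ be such that $\curl\tilde a$ is a finite measure,
and let $u$ be any weak solution of (\ref{NS}). Then
\begin{equation}\label{main1}
\sup_{0\le t<T}\|\curl\tilde u(t)\|_\Mm\le CM.
\end{equation}
In particular $\|\omega(t)\|_{L^1(\Omega)}\le CM$ for almost every $t$. Further,
the traces of $\nabla u$ and $p$ on the wall have integrable tangential
derivatives, and
\begin{equation}\label{main2}
\int_0^T\!\!\int_\Gamma\big(|\nabla_\Gamma\nabla u|+|\nabla_\Gamma p|\big)\,dS\,dt\le CM.
\end{equation}
The constant $C$ depends only on $\Omega$.
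\end{theorem}

\begin{remark}
No energy inequality, global or local, is assumed, and the solution need not come
from a particular approximation. If the energy inequality holds and the viscosity
is restored, (\ref{main1}) gives
$$\|\omega(t)\|_{L^1(\Omega)}\le
C\big(\|\curl\tilde a\|_\Mm+\nu^{-1}\|a\|^2_{L^2(\Omega)}\big).$$
Up to the value of $C$, this is the bound known in the periodic case.
\end{remark}

\begin{theorem}\label{th:2}
Under the assumptions of Theorem \ref{th:1},
\begin{equation}\label{main3}
\|\nabla^2u\|^4_{L^{4/3,4}(\Omega\times(0,T))}\le CM^2D,
\end{equation}
and
\begin{equation}\label{main4}
\|\nabla u\|^3_{L^{3/2,3}(\Gamma\times(0,T))}\le CMD,
\end{equation}
where $C$ depends only on $\Omega$.
\end{theorem}

\begin{remark}
Since $L^{4/3,4}\subset L^{4/3,\infty}$, estimate (\ref{main3}) contains the
no-slip version of Lions' bound. It gives $\nabla^2u\in L^r$ on bounded subsets
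of $\Omega\times(0,T)$ for every $r<4/3$. In (\ref{main4}) the exponent $3/2$ of
\cite{VY2} is obtained for the wall shear stress itself, without averaging. We do
not obtain at the wall the second Lorentz indices $4/3<s<4$, which \cite{VY1}
gives in the interior for suitable solutions.
\end{remark}

In a bounded domain the assumption on the data matters only at the initial time.

\begin{theorem}\label{th:3}
Let $\Omega$ be bounded, $a\in L^2_\sigma(\Omega)$, and let $u$ be any weak
solution of (\ref{NS}). Then for each $0<t_1<T$ the estimates
(\ref{main1})--(\ref{main4}) hold on the time interval $(t_1,T)$, with $M$
replaced by $(D/t_1)^{1/2}+D$.
\end{theorem}

\subsection{Notation and definitions}

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$ and
$\langle\cdot,\cdot\rangle$ for the integral of a product over $\Omega$. The
smooth solenoidal fields with compact support in $\Omega$ form the space
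$C^\infty_{0,\sigma}$. Its closures in $L^r$ and $H^1$ are $L^r_\sigma$ and
$H^1_{0,\sigma}$. The tangential gradient on $\Gamma$ is $\nabla_\Gamma$. If $g^*$
is the decreasing rearrangement of $|g|$, then
$\|g\|^s_{L^{r,s}}=\int_0^\infty(\tau^{1/r}g^*(\tau))^s\,d\tau/\tau$.

We put $\ell_0=5\operatorname{diam}\Omega$, so that $\ell_0^{-1}=0$ for the half
space. We fix a smooth extension $N$ of $n$ to $\overline\Omega$, constant in the
case of the half space. We also fix $\chi\in C_0^\infty(B(0,\frac14))$ with
$0\le\chi\le1$ and $\chi=1$ near the origin. The letter $C$ stands for constants
which depend only on $\Omega$ and on the exponents involved.

\begin{definition}
Let $a\in L^2_\sigma$. A weak solution of (\ref{NS}) is a bounded, weakly
continuous map $u:[0,T)\to L^2_\sigma$ such that $u(t)\in H^1_{0,\sigma}$ for
almost every $t$, $D<\infty$, and
$$
\int_0^T\big(-\langle u,\partial_t\phi\rangle+\langle\nabla u,\nabla\phi\rangle
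+\langle(u\cdot\nabla)u,\phi\rangle\big)dt=\langle a,\phi(0)\rangle
$$
for all solenoidal $\phi\in C_0^\infty(\Omega\times[0,T))$.
\end{definition}

\begin{remark}\label{r:mild}
A weak solution lies in $L^{10/3}(\Omega\times(0,T))$, so $f=-(u\cdot\nabla)u$
lies in $L^{5/4}(\Omega\times(0,T))$. With $A$ the Stokes operator, it satisfies
the integral equation (see \cite[Chapter V]{So})
\begin{equation}\label{mild}
u(t)=e^{-tA}a+\int_0^te^{-(t-s)A}Pf(s)\,ds.
\end{equation}
The pressure is given by $\nabla p=f+\Delta u-\partial_tu$. By Lemma \ref{l:known}
below, $\nabla u(t)$ and $p(t)$ belong to $W^{1,5/4}_{loc}(\overline\Omega)$ for
almost every $t$. This defines the traces in (\ref{main2}) and (\ref{main4}).
\end{remark}

\section{Wall estimates for the Stokes flow}

Let $P:L^r(\Omega)\to L^r_\sigma$ be the Helmholtz projection, and let
$A=-P\Delta$, with domain $W^{2,r}\cap W^{1,r}_0\cap L^r_\sigma$. We use only the
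following classical facts about these operators.

\begin{lemma}\label{l:known}\cite{BM,FS,Ga,GS,Sol}. Let $1<r<\infty$.

(i) For $f\in L^r(\Omega)$ and $\lambda\ne0$ with $|\arg\lambda|\le3\pi/4$, the
problem
$$\lambda v-\Delta v+\nabla\pi=f,\qquad\nabla\cdot v=0,\qquad v|_\Gamma=0$$
has a unique solution $v\in W^{2,r}$, $\nabla\pi\in L^r$, and
$$|\lambda|\|v\|_r+\ell_0^{-2}\|v\|_r+\|\nabla^2v\|_r+\|\nabla\pi\|_r\le C\|f\|_r.$$
If $f\in W^{k,r}$, then $v\in W^{k+2,r}$ and $\nabla\pi\in W^{k,r}$.

(ii) $P$ is bounded in $W^{k,r}$ for all $k\ge0$, and
$\|\nabla Pf\|_r\le C(\|\nabla f\|_r+\ell_0^{-1}\|f\|_r)$.

(iii) One has $\|\nabla^2v\|_r\le C\|Av\|_r$. The semigroup $e^{-tA}$ is bounded
and analytic, and for $1<r_1\le r$, $j=0,1,2$, $t>0$,
$$\|\nabla^je^{-tA}Pf\|_r\le
Ce^{-ct}t^{-\frac j2-\frac32(\frac1{r_1}-\frac1r)}\|f\|_{r_1},$$
where $c=0$ for the half space and $c>0$ for a bounded domain.

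(iv) For $T'<\infty$, the map $f\mapsto\int_0^te^{-(t-s)A}Pf(s)ds$ is bounded from
$L^r(\Omega\times(0,T'))$ to $L^r(0,T';W^{2,r})\cap W^{1,r}(0,T';L^r)$.
\end{lemma}

The divergence theorem for $N|g|^r$ gives the trace inequality
\begin{equation}\label{trace}
\|g\|^r_{L^r(\Gamma)}\le C\|g\|_r^{r-1}\big(\|\nabla g\|_r+\ell_0^{-1}\|g\|_r\big).
\end{equation}

To a velocity $v$ and a pressure $p$ we attach the array $S=(\nabla v,p)$. Only
derivatives of $S$ will be estimated, so the additive constant in $p$ plays no
role. For $f\in L^r(\Omega)$ and $t>0$ set
$$
\nabla\pi_f=f-Pf,\qquad v_f(t)=e^{-tA}Pf,\qquad\nabla p_f=(\Delta+A)v_f,\qquad
S_f=(\nabla v_f,p_f),
$$
and define
$$
J(f)=\int_0^\infty\|\nabla_\Gamma S_f(t)\|_{L^1(\Gamma)}\,dt\in[0,\infty].
$$
Thus $\pi_f$ is the solution of the Neumann problem in the Helmholtz
decomposition, and $p_f$ is the pressure of the Stokes flow which follows. For
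fixed $t>0$, Lemma \ref{l:known} shows that $f\mapsto\nabla S_f(t)$ is bounded
from $L^r$ to every $W^{k,r}$, hence to the bounded continuous functions on
$\overline\Omega$. By the theorems of Fatou and Tonelli, $J$ is a lower
semicontinuous seminorm on $L^r$, possibly infinite, and it satisfies Minkowski's
inequality for $L^r$-valued integrals.

We first treat forces which live at a single scale. Let $y\in\overline\Omega$, and
let $\ell$ be finite with $0<\ell\le\ell_0$. A field
$f\in C^\infty(\overline\Omega)$ is called an {\it atom of size} $\ell$ at $y$ if
it vanishes outside $B(y,\ell)$ and
$$|f|+\ell|\nabla f|\le\ell^{-2}.$$
An atom need not be solenoidal, and it need not vanish on $\Gamma$.

\begin{lemma}\label{l:atom}
Every atom satisfies $\|\nabla_\Gamma\pi_f\|_{L^1(\Gamma)}+J(f)\le C$, with $C$
independent of $y$ and $\ell$.
\end{lemma}

\noindent{\bf Proof.}\quad In this proof $q=4/3$ and
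$\rho(x)=(\ell^2+|x-y|^2)^{1/2}$. Note that
\begin{equation}\label{size}
\|f\|_q+\|\rho\nabla f\|_q\le C\ell^{1/4}.
\end{equation}
The fields $\tau_i=e_i\times N$, $i=1,2,3$, are tangent to $\Gamma$, and
$\sum_i|\tau_i\cdot\nabla g|^2=|\nabla_\Gamma g|^2$ there. Fix one of them, call
it $\tau$, and put $Y=\rho\tau$. In the half space $\tau$ is constant, and in a
bounded domain $\rho\le C$. In both cases
\begin{equation}\label{Y}
|\nabla^jY|\le C\rho^{1-j},\qquad j=0,1,2,3.
\end{equation}

\noindent{\bf A weighted trace inequality.} Suppose that $g$ and
$\nabla(\rho g)$ are in $L^q$. We apply the divergence theorem to $N\rho|g|^q$,
with a cut-off at infinity in the half space, and obtain
$$\int_\Gamma\rho|g|^q\,dS\le C\|g\|_q^{q-1}\big(\|g\|_q+\|\nabla(\rho g)\|_q\big).$$
The area of $\Gamma\cap B(y,R)$ is at most $CR^2$, so
$\int_\Gamma\rho^{-3}dS\le C\ell^{-1}$. By H\"older's inequality,
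\begin{equation}\label{wtrace}
\|g\|_{L^1(\Gamma)}\le C\ell^{-1/4}\|g\|_q^{1/4}
\big(\|g\|_q+\|\nabla(\rho g)\|_q\big)^{3/4}.
\end{equation}

\noindent{\bf The resolvent.} Let $(v,\pi)=(v_\lambda,\pi_\lambda)$ be the
solution in Lemma \ref{l:known} (i), and $S_\lambda=(\nabla v,\pi)$. We claim
that, uniformly in $\lambda$,
\begin{equation}\label{res}
\|\nabla S_\lambda\|_q+\|\nabla(Y\cdot\nabla S_\lambda)\|_q\le C\ell^{1/4}.
\end{equation}
The first term is bounded by Lemma \ref{l:known} (i) and (\ref{size}). For the
second we may assume that $Y$ has bounded support. Indeed, for $R\ge\ell$ the
fields $\chi((x-y)/R)Y$ satisfy (\ref{Y}) uniformly, and we can let $R\to\infty$
at the end. Set
$$w=\curl(v\times Y)=(Y\cdot\nabla)v-(v\cdot\nabla)Y+(\dv Y)v.$$
Since $v\in W^{3,q}$, we have $w\in W^{2,q}$. The field $w$ is solenoidal. It
vanishes on $\Gamma$, because $v$ does and $Y$ is tangent. Applying the first
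order operator which defines $w$ to the equation for $v$, we find
$$\lambda w-\Delta w+\nabla(Y\cdot\nabla\pi)=f_1,$$
where, by (\ref{Y}),
$$|f_1|\le C\big(\rho|\nabla f|+|f|+|\nabla\pi|+Z\big),\qquad
Z=|\nabla^2v|+\rho^{-1}|\nabla v|+\rho^{-2}|v|.$$
Since $2q<3$, Hardy's inequality in $\R^3$ gives, for $V\in W^{2,q}(\R^3)$,
$$\big\||x-y|^{-2}V\big\|_{L^q(\R^3)}\le C\big\||x-y|^{-1}\nabla V\big\|_{L^q(\R^3)}
\le C\|\nabla^2V\|_{L^q(\R^3)}.$$
Take for $V$ a Sobolev extension of $v$, obtained in the half space by a higher
order reflection. Then
$\|Z\|_q\le C(\|\nabla^2v\|_q+\ell_0^{-2}\|v\|_q)\le C\|f\|_q$, and so
$\|f_1\|_q\le C\ell^{1/4}$. Lemma \ref{l:known} (i), applied to $w$, yields
$$\|\nabla^2w\|_q+\|\nabla(Y\cdot\nabla\pi)\|_q\le C\ell^{1/4}.$$
Finally $|\nabla((Y\cdot\nabla)\nabla v)|\le|\nabla^2w|+CZ$, which proves
(\ref{res}).

\medskip
\noindent{\bf The Neumann part.} As $\lambda\to+\infty$ we have
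$\lambda v_\lambda\to Pf$ and $Av_\lambda\to0$ in $L^q$. Hence
$\nabla^2v_\lambda\to0$ and $\nabla\pi_\lambda\to\nabla\pi_f$. By (\ref{res}),
$$\|\nabla\pi_f\|_q+\|\nabla(Y\cdot\nabla\pi_f)\|_q\le C\ell^{1/4}.$$
Now (\ref{wtrace}) with $g=\tau\cdot\nabla\pi_f$ gives
$\|\nabla_\Gamma\pi_f\|_{L^1(\Gamma)}\le C$.

\medskip
\noindent{\bf The Stokes part.} Write
$v_f(t)=\frac1{2\pi i}\int e^{\lambda t}v_\lambda\,d\lambda$, where the contour
consists of the rays $|\arg\lambda|=3\pi/4$, $|\lambda|\ge1/t$, joined by an arc
of radius $1/t$ through the positive axis. We have
$\nabla p_f=\Delta v_f-\partial_tv_f$ and $\int e^{\lambda t}d\lambda=0$, so
$\nabla S_f(t)=\frac1{2\pi i}\int e^{\lambda t}\nabla S_\lambda\,d\lambda$.
Therefore (\ref{res}) implies
\begin{equation}\label{crit}
\|\nabla S_f(t)\|_q+\|\nabla(Y\cdot\nabla S_f(t))\|_q\le C\ell^{1/4}t^{-1}.
\end{equation}
This just fails to be integrable in $t$. We improve the first term to
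\begin{equation}\label{gain}
\|\nabla S_f(t)\|_q\le C\|Av_f(t)\|_q\le
C\ell^{1/4}t^{-1}\min\Big\{\frac t{\ell^2},\frac{\ell^2}t\Big\}^{3/16}.
\end{equation}
For $t\ge\ell^2$ this is Lemma \ref{l:known} (iii) with $r_1=8/7$, because
$\|f\|_{8/7}\le C\ell^{5/8}$. For $t\le\ell^2$, take $\phi\in C^\infty_{0,\sigma}$
with $\|\phi\|_4\le1$, and put $z=e^{-tA}\phi$. Then
$$\langle Av_f(t),\phi\rangle=-\langle Pf,\Delta z\rangle
=\langle\nabla Pf,\nabla z\rangle-\int_\Gamma Pf\cdot\partial_nz\,dS.$$
From Lemma \ref{l:known} (ii), (iii) and (\ref{trace}),
$$\|\nabla Pf\|_q\le C\ell^{-3/4},\quad\|Pf\|_{L^q(\Gamma)}\le C\ell^{-1/2},\quad
\|\nabla z\|_4\le Ct^{-1/2},\quad\|\nabla z\|_{L^4(\Gamma)}\le Ct^{-5/8}.$$
By duality,
$$\|Av_f(t)\|_q\le C\big(\ell^{-3/4}t^{-1/2}+\ell^{-1/2}t^{-5/8}\big)
\le C\ell^{1/4}t^{-1}(t/\ell^2)^{3/8},$$
and (\ref{gain}) follows. We insert (\ref{crit}) and (\ref{gain}) into
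(\ref{wtrace}), with $g=\tau\cdot\nabla S_f(t)$, and get
$$\|\nabla_\Gamma S_f(t)\|_{L^1(\Gamma)}\le
Ct^{-1}\min\Big\{\frac t{\ell^2},\frac{\ell^2}t\Big\}^{3/64}.$$
The integral of the right-hand side over $(0,\infty)$ is finite and independent
of $\ell$. $\quad\Box$

\medskip
The next result is the linear estimate which matches (\ref{hardy}).

\begin{proposition}\label{p:force}
Let $f\in C_0^\infty(\Omega\times\R)$, let
$v(t)=\int_{-\infty}^te^{-(t-s)A}Pf(s)ds$, and let $p$ be the corresponding
pressure. Then
\begin{equation}\label{force}
\int_\R\int_\Gamma\big(|\nabla_\Gamma\nabla v|+|\nabla_\Gamma p|\big)\,dS\,dt
\le C\int_\R\int_\Omega\frac{|f|}d\,dx\,dt.
\end{equation}
Further, if $g\in L^{4/3}(\Omega)$ has compact support in $\Omega$, then
\begin{equation}\label{Jd}
J(g)\le C\|g/d\|_1.
\end{equation}
\end{proposition}

\noindent{\bf Proof.}\quad Time derivatives of $v$ are given by the same formula
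with time derivatives of $f$. By Lemma \ref{l:known} (i), $v$ and $\nabla p$ are
therefore smooth functions of $t$ with values in every $H^k(\Omega)$. Put
$S=(\nabla v,p)$.

\medskip
\noindent{\bf Forces made of atoms.} Suppose that each $f(t)$ is $\alpha(t)$
times an atom of a fixed size, where $\alpha\ge0$ is bounded with compact
support. Since $\nabla p=(f-Pf)+(\Delta+A)v$,
$$\nabla S(t)=(0,\nabla\pi_{f(t)})+\int_{-\infty}^t\nabla S_{f(s)}(t-s)\,ds.$$
By (\ref{gain}) the integral converges absolutely in $L^{4/3}$. So the same
identity holds, up to constants, for the traces of $S$ on $\Gamma$, and then for
their tangential derivatives in the sense of distributions. Lemma \ref{l:atom}
and Fubini's theorem give
\begin{equation}\label{alpha}
\int_\R\|\nabla_\Gamma S(t)\|_{L^1(\Gamma)}\,dt\le C\int_\R\alpha(t)\,dt.
\end{equation}

\noindent{\bf Decomposition of a general force.} Cover the spatial support of $f$
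by finitely many balls $B(y,d(y)/4)$, and take a subordinate nonnegative
partition of unity. The left side of (\ref{force}) is subadditive, and the right
side is additive over the pieces. Hence we may assume that $f$ is supported in
$B(y,\ell/4)\times\R$ with $\ell=d(y)$. We claim that
\begin{equation}\label{dec}
f=(\partial_t-\Delta)\curl\psi+\nabla\varphi+f_\sharp,
\end{equation}
where $\psi,\varphi,f_\sharp\in C_0^\infty(B(y,3\ell/4)\times\R)$ and
\begin{equation}\label{sharp}
\int_\R\big(\|f_\sharp(t)\|_\infty+\ell\|\nabla f_\sharp(t)\|_\infty\big)dt
\le C\ell^{-3}\|f\|_{L^1(\R^3\times\R)}.
\end{equation}
This claim does not involve $\Omega$, so by parabolic scaling we take $y=0$ and
$\ell=1$. Let $G$ be the heat kernel, extended by zero to $t\le0$, and let
$\chi_0\in C_0^\infty(\R)$ equal $1$ near $0$. The truncated kernels
$E=\chi/(4\pi|x|)$ and $H=\chi(x)\chi_0(t)G$ satisfy
$$-\Delta E=\delta+h_1,\qquad(\partial_t-\Delta)H=\delta+h_2,$$
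with $h_1\in C_0^\infty(B(0,\frac14))$ and
$h_2\in C_0^\infty(B(0,\frac14)\times\R)$. Put $b=E*_xf$, and take
$$\psi=H*\curl b,\qquad\varphi=-\dv b,\qquad
f_\sharp=-h_1*_xf-\curl\curl(h_2*b).$$
Then (\ref{dec}) follows from $-\Delta b=\curl\curl b-\nabla\dv b$. Estimate
(\ref{sharp}) follows from the smoothness of $h_1,h_2$ and from
$\|b\|_{L^1}\le C\|f\|_{L^1}$.

By (\ref{dec}), the Stokes flows driven by $f$ and by $f_\sharp$ differ by the
pair $(\curl\psi,\varphi)$, which vanishes near $\Gamma$. The force $f_\sharp$ is
made of atoms of size $\ell$, and by (\ref{sharp}) we can take
$\int\alpha\,dt\le C\ell^{-1}\|f\|_{L^1}$. Since $d\le2\ell$ on the support of
$f$, (\ref{alpha}) gives (\ref{force}).

For $g\in C_0^\infty(\Omega)$, apply (\ref{force}) to $f=\eta_m(t)g(x)$, where
$\eta_m\ge0$ is an approximate identity. For each $t>0$ the solutions converge in
every $H^k$ to the Stokes flow $(v_g,\nabla p_g)(t)$, and Fatou's lemma gives
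(\ref{Jd}). The general case follows by mollification and the lower
semicontinuity of $J$. $\quad\Box$

\medskip
Hardy's inequality fails in $L^1$, so (\ref{Jd}) does not cover data with
integrable vorticity. For these we recover a field from its curl, modulo
gradients, by a kernel supported in a cone which points out of $\Omega$. Kernels
of this kind are familiar from the Bogovski\u{\i} and regularized Poincar\'e
operators, see \cite{CM}.

\begin{proposition}\label{p:data}
If $a\in L^2_\sigma$ and $\mu=\curl\tilde a$ is a finite measure, then
$J(a)\le C\|\mu\|_\Mm$.
\end{proposition}

\noindent{\bf Proof.}\quad We first show that for all $f\in C_0^\infty(\R^3)$,
\begin{equation}\label{Jcurl}
J(f|_\Omega)\le C\big(\|\curl f\|_{L^1(\R^3)}+\ell_0^{-1}\|f\|_{L^1(\R^3)}\big).
\end{equation}
Choose $r_0$ so that, for every $x_0\in\Gamma$, the signed distance $\bar d$
(positive in $\Omega$) is smooth and satisfies $|\nabla\bar d+n(x_0)|\le1/4$ in
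$B(x_0,2r_0)$. For the half space we take $r_0=\infty$. In a bounded domain we
use a fixed finite partition of unity near $\overline\Omega$, and estimate the
interior piece by (\ref{Jd}). So it is enough to consider $f$ supported in one
ball $B(x_0,r_0)$.

Let $\kappa$ be a smooth function on the unit sphere with integral $1$, supported
where $z\cdot n(x_0)>1/2$. Set
$$K(z)=\chi(z/r_0)\,\kappa(z/|z|)\,z/|z|^3.$$
Then $\dv K=\delta+h_0$, where $h_0\in C_0^\infty(\R^3)$, and $h_0=0$ for the half
space. We have $f+h_0*f=\sum_jK_j*\partial_jf$, which can be written as
\begin{equation}\label{cone}
f=\nabla\sum_jK_j*f_j+\int_{\R^3}\curl f(y)\times K(\cdot-y)\,dy-h_0*f.
\end{equation}
Let $y\in B(x_0,r_0)$, $x\in\Omega$ and $K(x-y)\ne0$. Then
$0<\bar d(x)\le\bar d(y)-|x-y|/4$. Hence
\begin{equation}\label{supp}
y\in\Omega\qquad\mbox{and}\qquad|x-y|\le4d(y).
\end{equation}
In particular the first term of (\ref{cone}) is the gradient of a smooth function
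with bounded support in $\overline\Omega$, and $P$ annihilates it. The last term
occurs only for bounded $\Omega$, and it is $C\|f\|_{L^1}$ times an atom of size
$\ell_0$.

For the middle term, let $e$ be a unit vector, $y\in\Omega\cap B(x_0,r_0)$, and
let $b$ be the restriction of $e\times K(\cdot-y)$ to $\Omega$. Split
$b=b_1+b_2$, with $b_1=\chi((x-y)/d(y))\,b$. Since $|b|\le C|x-y|^{-2}$, the field
$b_1$ is in $L^{4/3}$, has compact support in $\Omega$, and $\|b_1/d\|_1\le C$. By
(\ref{supp}), $b_2$ is a bounded multiple of an atom of size $5d(y)$. Thus
$J(b)\le C$, by (\ref{Jd}) and Lemma \ref{l:atom}. Also
$\|b\|_{4/3}\le Cd(y)^{1/4}$, so the integral in (\ref{cone}) converges in
$L^{4/3}(\Omega)$. Minkowski's inequality proves (\ref{Jcurl}).

Now $\tilde a$ is solenoidal in $\R^3$ and square integrable. So it is given by
the Biot-Savart law, and
\begin{equation}\label{BS}
|\tilde a(x)|\le C\int|x-y|^{-2}\,d|\mu|(y),\qquad
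\int_{B(0,R)}|\tilde a|\,dx\le CR\|\mu\|_\Mm.
\end{equation}
Let $f_R$ be the mollification of $\chi(x/R)\tilde a$ at scale $1/R$. By
(\ref{BS}), the right side of (\ref{Jcurl}) for $f_R$ is at most $C\|\mu\|_\Mm$.
As $R\to\infty$ we have $f_R\to a$ in $L^2(\Omega)$, and the lower semicontinuity
of $J$ ends the proof. $\quad\Box$

\section{$L^1$ estimates for the vorticity of weak solutions}

The results of Section 2 will show that each component of $\omega$ solves a
Neumann problem with integrable data. A weak solution is too rough for this
problem to be tested with a function of $\omega$. We therefore regularize with
the Neumann heat semigroup $F(t)$ of $\Omega$.

The operator $F(t)$ is a contraction in every $L^r$, and for $t>0$ it maps $L^2$
continuously into
$$\Dd=\Big\{\phi\in\bigcap_kH^k(\Omega):\ \partial_n\phi=0\mbox{ on }\Gamma\Big\}.$$
By duality it maps finite measures $\sigma$ on $\overline\Omega$ boundedly into
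$L^2$, and $\|F(t)\sigma\|_1\le\|\sigma\|_\Mm$. We also have
\begin{equation}\label{grad}
\|\nabla F(t)\psi\|_r\le Ct^{-1/2}\|\psi\|_r,\qquad r=2,\infty,\quad0<t\le1.
\end{equation}
This follows by reflection in the half space; for bounded domains see
\cite[Lemma 1.3]{Wi}. The next lemma is a commutator estimate of DiPerna-Lions
type \cite{DL}. Its proof follows the semigroup argument of Ambrosio and Trevisan
\cite{AT}.

\begin{lemma}\label{l:comm}
For $u\in H^1_{0,\sigma}$, $\theta\in L^2(\Omega)$ and $0<\eps\le1$, define
$r_\eps\in L^2(\Omega)$ by
$$\langle r_\eps,\psi\rangle=\langle u\cdot\nabla F(\eps)\theta,\psi\rangle
+\langle\theta,u\cdot\nabla F(\eps)\psi\rangle,\qquad\psi\in L^2(\Omega).$$
Then $\|r_\eps\|_1\le C\|\nabla u\|_2\|\theta\|_2$, and $\|r_\eps\|_1\to0$ as
$\eps\to0$.
\end{lemma}

\noindent{\bf Proof.}\quad For fixed $\eps$, the map $(u,\theta)\mapsto r_\eps$ is
continuous from $L^2\times L^2$ to $L^2$. So it suffices to prove the bound for
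$u\in C^\infty_{0,\sigma}$ and $\theta\in C_0^\infty(\Omega)$. Let
$\psi\in C_0^\infty(\Omega)$, and put
$$\alpha=F(s)\theta,\qquad\beta=F(\eps-s)\psi,\qquad
I(s)=\langle u\cdot\nabla\alpha,\beta\rangle.$$
Then $\langle r_\eps,\psi\rangle=I(\eps)-I(0)$. Integration by parts and
$\nabla\cdot u=0$ give
$$I'(s)=-\langle\Delta\alpha,u\cdot\nabla\beta\rangle
-\langle u\cdot\nabla\alpha,\Delta\beta\rangle
=\sum_{i,j}\int_\Omega(\partial_iu_j+\partial_ju_i)\,
\partial_i\alpha\,\partial_j\beta\,dx.$$
By (\ref{grad}),
$|I'(s)|\le Cs^{-1/2}(\eps-s)^{-1/2}\|\nabla u\|_2\|\theta\|_2\|\psi\|_\infty$.
Integrating in $s$ proves the bound. For the same smooth $u$ and $\theta$,
$$r_\eps=u\cdot\nabla\big(F(\eps)\theta-\theta\big)
+\big(u\cdot\nabla\theta-F(\eps)(u\cdot\nabla\theta)\big)$$
tends to zero in $L^1$. The general case follows from the bound by density.
$\quad\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{th:1}.}\quad The constants $C$ below do not
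depend on $T$, so we may assume $T<\infty$. Put $\mu=\curl\tilde a$.

\medskip
\noindent{\bf The wall estimate.} Let $f=-(u\cdot\nabla)u$. By Hardy's inequality
$\|u/d\|_2\le C\|\nabla u\|_2$, we have (\ref{hardy}), and so
$\int_0^T\|f/d\|_1dt\le CD$. Truncating and mollifying, we find
$f_m\in C_0^\infty(\Omega\times(0,T))$ such that
$$f_m\to f\ \mbox{ in }L^{5/4}(\Omega\times(0,T)),\qquad
f_m/d\to f/d\ \mbox{ in }L^1(\Omega\times(0,T)).$$
Let $u_m$ be given by (\ref{mild}) with $f_m$ in place of $f$. Let $p_m$ be its
pressure, and $S_m=(\nabla u_m,p_m)$. By Lemma \ref{l:known} (iv),
$$u_m-u\to0\ \mbox{ in }L^{5/4}(0,T;W^{2,5/4})\cap C([0,T];L^{5/4}),\qquad
\nabla(p_m-p)\to0\ \mbox{ in }L^{5/4}.$$
Hence $\nabla_\Gamma S_m\to\nabla_\Gamma(\nabla u,p)$ in the sense of
distributions on $\Gamma\times(0,T)$. By Propositions \ref{p:force} and
\ref{p:data}, $\nabla_\Gamma S_m$ is a Cauchy sequence in
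$L^1(\Gamma\times(0,T))$, and its limit has norm at most $CM$. This proves
(\ref{main2}).

\medskip
\noindent{\bf The Neumann problem for $\omega$.} For $t>0$ the field
$\omega_m=\curl u_m$ is smooth up to the wall, and
$\partial_t\omega_m-\Delta\omega_m=\curl f_m$. On $\Gamma$ we have
$\partial_tu_m=f_m=0$, and therefore
$$\curl\omega_m=-\nabla p_m,\qquad\dv\omega_m=0\qquad\mbox{on }\Gamma.$$
Up to terms bounded by $C|\nabla_\Gamma\omega_m|$, the left-hand sides equal
$n\times\partial_n\omega_m$ and $n\cdot\partial_n\omega_m$. Taking the tangential
part of the first identity, we conclude that
$$|\partial_n\omega_m|\le C|\nabla_\Gamma S_m|\qquad\mbox{on }\Gamma.$$
The same holds for differences $u_m-u_{m'}$. So $\partial_n\omega_m$ converges in
$L^1(\Gamma\times(0,T))$ to a field $\zeta$ with $\|\zeta\|_{L^1}\le CM$.

Let $\phi$ be a vector field with components in $\Dd$. Since $u_m$ vanishes on
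$\Gamma$, we have $\langle\omega_m(t),\phi\rangle=\langle u_m(t),\curl\phi\rangle$.
As $t\to0$ this tends to $\langle a,\curl\phi\rangle=\int\phi\cdot d\mu$. Thus
$$\langle u_m(t),\curl\phi\rangle=\int\phi\cdot d\mu+\int_0^t\Big(
\langle\omega_m,\Delta\phi\rangle+\langle f_m,\curl\phi\rangle
+\int_\Gamma\partial_n\omega_m\cdot\phi\,dS\Big)ds.$$
Every term converges as $m\to\infty$. For $u\in H^1_{0,\sigma}$ we also have
$$-\langle(u\cdot\nabla)u,\curl\phi\rangle=\langle\omega,(u\cdot\nabla)\phi\rangle
+\langle(\omega\cdot\nabla)u,\phi\rangle.$$
This is clear for $u\in C^\infty_{0,\sigma}$, and both sides are continuous in
$H^1$. Now fix a Cartesian component $\theta=\omega_i$, and define measures on
$\overline\Omega$ by
$$\sigma(s)=(\omega\cdot\nabla u_i)(s)\,dx+\zeta_i(s)\,dS,\qquad\mbox{so that}
\qquad\int_0^T\|\sigma(s)\|_\Mm\,ds\le CM.$$
For all scalar $\phi\in\Dd$, and all $t$ with $u(t)\in H^1_{0,\sigma}$, we have
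shown that
\begin{equation}\label{neu}
\langle\theta(t),\phi\rangle=\int\phi\,d\mu_i+\int_0^t\Big(
\langle\theta,\Delta\phi+u\cdot\nabla\phi\rangle+\int\phi\,d\sigma(s)\Big)ds.
\end{equation}

\noindent{\bf The truncated energy.} Take $\phi=F(\eps)\psi$ in (\ref{neu}), with
$\psi\in L^2$. We find that $\theta_\eps=F(\eps)\theta$ belongs to
$W^{1,1}(0,T;L^2)$ and satisfies
$$\partial_t\theta_\eps+u\cdot\nabla\theta_\eps-\Delta\theta_\eps
=F(\eps)\sigma+r_\eps,\qquad\partial_n\theta_\eps|_\Gamma=0,\qquad
\theta_\eps(0)=F(\eps)\mu_i.$$
Here $r_\eps(t)$ is the commutator of Lemma \ref{l:comm} for $u(t)$ and
$\theta(t)$. By that lemma and dominated convergence,
$\int_0^T\|r_\eps\|_1dt\to0$.

For $k>0$ define $B_k$ by $B_k(0)=0$ and $B_k'(s)=\max\{-k,\min\{s,k\}\}$. Then
$0\le B_k(s)\le\min\{k|s|,s^2/2\}$. Multiply the equation by
$B_k'(\theta_\eps)$ and integrate. The drift term vanishes, because
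$u\in L^2_\sigma$ and $\nabla B_k(\theta_\eps)\in L^2$. We get
$$\int_\Omega B_k(\theta_\eps(t))\,dx+\int_0^t\|\nabla B_k'(\theta_\eps)\|_2^2\,ds
\le k\Big(\|\mu\|_\Mm+\int_0^T\big(\|\sigma\|_\Mm+\|r_\eps\|_1\big)ds\Big).$$
Let $\eps\to0$. Recall that $\theta(t)\in W^{1,5/4}_{loc}$ for almost every $t$,
so that the chain rule applies and $\nabla\theta=0$ almost everywhere on each
level set. By lower semicontinuity,
\begin{equation}\label{trunc}
\int_\Omega B_k(\theta(t))\,dx\le CkM\quad\mbox{for a.e. }t,\qquad\quad
\iint_{\{|\theta|\le k\}}|\nabla\theta|^2\,dx\,dt\le CkM.
\end{equation}
As $k\to0$, $B_k(s)/k\to|s|$. So the first inequality and Fatou's lemma give
$\|\omega(t)\|_1\le CM$ for almost every $t$. When $u(t)\in H^1_{0,\sigma}$, this
norm equals $\|\curl\tilde u(t)\|_\Mm$. The weak continuity of $u$ extends the
bound to every $t$, which is (\ref{main1}). $\quad\Box$

\section{Estimates for the second derivatives and the wall shear stress}

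\noindent{\bf Proof of Theorem \ref{th:2}.}\quad We combine (\ref{trunc}) with the
bound $\omega\in L^2$, in the manner of \cite{BG,Li}. Let $Q=\Omega\times(0,T)$,
and let $\theta$ again be a component of $\omega$. The second inequality in
(\ref{trunc}) holds on $Q$ also when $T=\infty$, and it is trivial for $k=0$.

\medskip
\noindent{\bf Estimate for $\nabla\omega$.} Rearrangements are taken on $Q$. Given
$s>0$, put $k=\theta^*(s)$, so that $|\{|\theta|>k\}|\le s$. By (\ref{trunc}) and
Chebyshev's inequality, for all $\Lambda>0$,
$$|\{|\nabla\theta|>\Lambda\}|\le s+CkM\Lambda^{-2}.$$
It follows that $(\nabla\theta)^*(2s)^2\le CM\theta^*(s)/s$. Therefore
\begin{equation}\label{gradom}
\|\nabla\theta\|^4_{L^{4/3,4}(Q)}=\int_0^\infty s^2(\nabla\theta)^*(s)^4\,ds
\le CM^2\int_0^\infty\theta^*(s)^2\,ds\le CM^2D.
\end{equation}

\noindent{\bf Estimate for $\nabla^2u$.} For $\lambda>0$ let
$R_\lambda=\nabla^2(\lambda+A)^{-1}P$, acting at each fixed time. By Lemma
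\ref{l:known} (i), these operators are uniformly bounded in $L^{5/4}(Q)$ and in
$L^{3/2}(Q)$. By real interpolation they are uniformly bounded in $L^{4/3,4}(Q)$.

For almost every $t$ we have $u(t)\in H^1_{0,\sigma}$ and, by (\ref{gradom}),
$-\Delta u=\curl\omega\in L^{5/4}+L^{3/2}$. The field
$(\lambda+A)^{-1}P(\curl\omega+\lambda u)$ belongs to $H^1_{0,\sigma}$, because
$W^{2,r}\subset H^1$ for $6/5\le r\le2$. It solves the same variational resolvent
problem as $u$, so the two coincide. Hence
$$\nabla^2u=R_\lambda\curl\omega+\lambda R_\lambda u.$$
As $\lambda\to0$ the last term tends to zero in $L^\infty(0,T;L^2)$. Fatou's
lemma and (\ref{gradom}) give (\ref{main3}).

\medskip
\noindent{\bf Estimate on the wall.} Let $m(k)$ be the measure of
$\{|\theta|>k\}$ in $Q$, and let $m_\Gamma(k)$ be the measure of the corresponding
set in $\Gamma\times(0,T)$. We first check that
\begin{equation}\label{low}
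\ell_0^{-2}\,k\,m(k)\le CM.
\end{equation}
There is nothing to prove for the half space. In a bounded domain
$\|a\|_{4/3}\le C\|\curl\tilde a\|_\Mm$ by (\ref{BS}), and
$\|(u\cdot\nabla)u\|_{4/3}\le C\|\nabla u\|_2^2$. Then (\ref{mild}) and Lemma
\ref{l:known} (iii) give $\int_0^T\|\nabla u\|_{4/3}\,dt\le CM$. So
$\|\theta\|_{L^1(Q)}\le CM$, which implies (\ref{low}).

Put $g=\min\{(|\theta|-k)_+,k\}$. Then $\|g\|^2_{L^2(Q)}\le k^2m(k)$, and
$\|\nabla g\|^2_{L^2(Q)}\le CkM$ by (\ref{trunc}). We integrate (\ref{trace}) with
$r=2$ in time and use (\ref{low}). This yields
$$k^2m_\Gamma(2k)\le\int_0^T\!\!\int_\Gamma g^2\,dS\,dt
\le Ck\,m(k)^{1/2}(kM)^{1/2}.$$
Consequently
$$\|\theta\|^3_{L^{3/2,3}(\Gamma\times(0,T))}
\le C\int_0^\infty k^2m_\Gamma(2k)^2\,dk\le CM\int_0^\infty k\,m(k)\,dk\le CMD.$$
On $\Gamma$ the conditions $u=0$ and $\nabla\cdot u=0$ imply $|\nabla u|=|\omega|$.
This proves (\ref{main4}). $\quad\Box$

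\medskip
\noindent{\bf Proof of Theorem \ref{th:3}.}\quad There is $t_0\in(0,t_1)$ with
$u(t_0)\in H^1_{0,\sigma}$ and $\|\nabla u(t_0)\|_2^2\le D/t_1$. Since $\Omega$ is
bounded,
$$\|\curl\tilde u(t_0)\|_\Mm=\|\omega(t_0)\|_1\le C(D/t_1)^{1/2}.$$
The function $u(t_0+\cdot)$ is a weak solution with initial value $u(t_0)$, and
Theorems \ref{th:1} and \ref{th:2} apply to it. $\quad\Box$

\end{document}
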